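\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Kirwan's conjecture]{Loewner evolution along a trajectory arc and Kirwan's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Kirwan's conjecture: if $g(z)=z+b_0+b_1z^{-1}+\cdots$ is univalent in $|z|>1$, then $\re(nb_1-b_n)\le n$ for every $n\ge2$. We also find the cases of equality and a quadratic remainder with the best constant. The proof transports a quadratic differential along a two-slit Loewner evolution on one of its trajectories, with the speeds of the two tips dictated by $g$. The same method gives the asymptotic answer to a problem of Bombieri: the least constant $c_n$ such that $n-\re a_n\le c_n(2-\re a_2)$ for all normalized univalent functions in the disc satisfies $c_n\sim\frac14n^3\log n$.
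\end{abstract}

\maketitle

\section*{Introduction}
Let $\Sigma$ be the class of functions
\[g(z)=z+b_0+\frac{b_1}{z}+\frac{b_2}{z^2}+\cdots\]
that are analytic and univalent in $1<|z|<\infty$. Let $\cS$ be the class of univalent functions $f(z)=z+a_2z^2+\cdots$ in the unit disc $\mathbb D$. The area theorem states that $\sum k|b_k|^2\le1$. Hence $\re b_1\le1$, with equality only for $z+b_0+1/z$, which omits a horizontal segment. It also shows that $|b_n|^2\le 2(1-\re b_1)/n$ for $n\geq2$. \emph{Kirwan's conjecture} asserts that the real part of $b_n$ obeys a bound which is linear in $1-\re b_1$, namely
\begin{equation}\re(nb_1-b_n)\le n\qquad\text{for all }g\in\Sigma\text{ and }n\ge2.\label{kirwan}\end{equation}
See \cite{Sch}, \cite{SW} and \cite{LShigh} for the conjecture and the evidence for it.

For real coefficients, (\ref{kirwan}) comes down to $|\sin n\theta|\le n|\sin\theta|$. For complex coefficients, the cases $n=2,3$ go back to Garabedian and Schiffer \cite{GS}, and the corresponding families of functionals are analysed by Leung and Schober in \cite{LSlow}. For general $n$, Leung and Schober \cite{LShigh} showed that $\re(\lambda b_1-b_n)\le\lambda$ once $\lambda$ is large enough in terms of $n$. We know of no earlier proof of (\ref{kirwan}) for any $n\ge4$. In this paper we prove it for all $n$.

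Our starting point is an idea of Tsai \cite{Tsai}. If a Loewner evolution runs along trajectory arcs of a quadratic differential, then the pull-back of the differential keeps a fixed algebraic form, and the evolution reduces to finitely many ordinary differential equations. Section 5.1 of \cite{Tsai} allows several slits with arbitrary speeds. Tsai uses this to compute driving functions. We apply it to the segment omitted by $z+1/z$, and choose the speeds of its two tips to match the Loewner chain of an arbitrary competitor $g$. The result is an exact formula for $b_n$.

We combine this formula with a quadratic identity modelled on the proofs of the Bieberbach conjecture by de Branges \cite{dB} and Weinstein \cite{Wei}. Their weights correspond to the case in which only one tip moves. The remaining step is to show that this case dominates all others.

We also treat a problem of Bombieri. He showed that there are constants $c_n$ with
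\begin{equation}n-\re a_n\le c_n(2-\re a_2)\qquad\text{for all }f\in\cS,\label{bomb}\end{equation}
and Problem 6.3 of \cite{HL} asks for their size; see also \cite{Bsh}, \cite{AB}. From now on $c_n$ is the least such constant. We write $c_n^*\le c_n$ for the upper limit of $(n-\re a_n)/(2-\re a_2)$ as $f$ tends to the Koebe function $z/(1-z)^2$. A conjecture in \cite{Bom} predicted that $c_n^*=(n^3-n)/6$. Greiner and Roth \cite{GR} disproved it by showing that $c_3^*=4e/(e-1)$, and Leung \cite{Leung} obtained $c_n^*\ge(n-1)(2n^2-4n+3)/3$; see also \cite{Efr}. We will see that the true order of growth is $n^3\log n$.

\section{Main results}
We first recall the facts we need about Loewner chains; see Theorems 6.1--6.3 of \cite{Pom}. A \emph{Loewner chain} is a family of univalent functions $h_t(z)=e^tz+\cdots$ on $\mathbb D$, $t\ge0$, with increasing images. Every function in $\cS$ is the initial element of a Loewner chain. Every chain is locally Lipschitz in $t$, locally uniformly in $z$, and for almost every $t$
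\begin{equation}\dot h_t(z)=zh_t'(z)\int_{\mathbb T}\frac{1+\kappa z}{1-\kappa z}\,d\mu_t(\kappa),\label{LK}\end{equation}
where $(\mu_t)$ is a measurable family of probability measures on the unit circle $\mathbb T$. Conversely, each such family arises from exactly one chain. A dot denotes the derivative in $t$, and equations involving it are understood to hold for almost every $t$.

Let $g\in\Sigma$. The coefficient $b_0$ plays no part in our results, so we may assume that $g$ omits $0$. Choose a Loewner chain with $h_0(z)=1/g(1/z)$ and write
\[\frac{e^t}{h_t(z)}=\frac1z+b_0(t)+z+\sum_{k=1}^\infty\beta_k(t)z^k.\]
The functions $\beta_k(t)$ are locally absolutely continuous, and they are bounded by the area theorem. We put
\[B_k=\beta_k(0),\qquad\delta=1-\re b_1.\]
Thus $B_1=b_1-1$ and $B_k=b_k$ for $k\ge2$. For $t\ge0$ and $\kappa\in\mathbb T$ define
\[Y_k=\bar\kappa-\kappa+\sum_{j=1}^kj\beta_j(t)\kappa^{-j}\quad(k\ge0),\qquad Z_k=\kappa^k(Y_k+Y_{k-1})\quad(k\ge1).\]
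For a bounded continuous function $X(t,\kappa)$ we write
\[\langle X\rangle=\int_{\mathbb T}X\,d\mu_t,\qquad\I[X]=\int_0^\infty e^{-2t}\langle X\rangle\,dt.\]

Let $\chi_n$ be the polynomial of degree $n-1$ given by
\[\chi_n(z+z^{-1})=\frac{z^n-z^{-n}}{z-z^{-1}}=z^{n-1}+z^{n-3}+\cdots+z^{1-n}.\]
For $n\ge2$ the quadratic differential $(n-\chi_n(w))dw^2$ is positive along $(-2,2)$; that is, this segment is one of its trajectory arcs. We shorten the segment from both ends by setting
\begin{equation}c(t)=\langle\re\kappa\rangle,\quad m(t)=-2\int_0^te^{-s}c(s)\,ds,\quad J_t(z)=m(t)+e^{-t}(z+z^{-1}).\label{J}\end{equation}
Since $|c|\le1$, we have
\begin{equation}|m(t)|\le2(1-e^{-t}),\label{m}\end{equation}
so $J_t(\mathbb T)$ is a subarc of $[-2,2]$. Our first theorem expresses the coefficients of $g$ in terms of these subarcs.

\begin{theorem}\label{formula}
Suppose that $g\in\Sigma$ and that $V=\sum_{k\ge1}\lambda_k\chi_k$ is a real polynomial. Define real functions $u_k=u_{-k}$ by
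\begin{equation}V(J_t(z))=\sum_{k\in\mathbb Z}u_k(t)z^k.\label{u}\end{equation}
Then
\begin{equation}-\sum_{k\ge1}\lambda_kB_k=\I\Big[2(\kappa u_0+u_1)Y_0-\sum_{k\ge1}u_kY_0Z_k\Big],\label{complex}\end{equation}
and
\begin{equation}-\re\sum_{k\ge1}\lambda_kB_k=\I\Big[u_0|Y_0|^2-\sum_{k\ge1}u_k\re(Y_0Z_k)\Big].\label{real}\end{equation}
\end{theorem}

From this we will deduce Kirwan's conjecture in the following stronger form.

\begin{theorem}\label{main}
Suppose that $g\in\Sigma$ and $n\ge2$. Then
\begin{equation}|\re b_n|+\frac14\sum_{k=1}^{n-1}k(n-k)|B_k|^2\le n(1-\re b_1).\label{strong}\end{equation}
In particular (\ref{kirwan}) holds, with equality if and only if $g(z)=z+b_0+1/z$. For each $n$, the factor $1/4$ in (\ref{strong}) cannot be increased. The factor $n$ on the right cannot be decreased, even if the sum is omitted.
\end{theorem}

Applying Theorem \ref{formula} to odd functions gives the size of Bombieri's constants.

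\begin{theorem}\label{bombieri}
As $n\to\infty$, both $c_n$ and $c_n^*$ are equal to
\[\tfrac14n^3\log n+O\big(n^3\sqrt{\log n}\big).\]
\end{theorem}

In Section 2 we study the coefficients $u_k$. Section 3 contains the proofs of Theorems \ref{formula} and \ref{main}, and Section 4 that of Theorem \ref{bombieri}. Two variants of Theorem \ref{main} are given in Section 5.

\section{Quadratic differentials on subarcs of a segment}
In this section $c:[0,\infty)\to[-1,1]$ may be any measurable function, and $m$, $J_t$ are defined from it by (\ref{J}).

\subsection*{The transport equation}
We have $\dot J_t=-e^{-t}(z+2c+z^{-1})$, so $\dot J_t=zJ_t'q_t$, where
\begin{equation}q_t(z)=\frac{1+2cz+z^2}{1-z^2}=\sum_{\omega=\pm1}\frac{1+\omega c}{2}\cdot\frac{1+\omega z}{1-\omega z}.\label{q}\end{equation}
This is a Loewner equation for two slits with speeds $(1\pm c)/2$. The pull-back of $V(w)dw^2$ under $J_t$ is $W_t(z)J_t'(z)^2dz^2$, where $W_t=V\circ J_t$ is a Laurent polynomial of fixed degree and
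\begin{equation}\dot W_t=zW_t'q_t.\label{transport}\end{equation}
In \cite{Tsai} the pull-back is followed through its zeros and poles. We follow the coefficients of $W_t$ instead, since they satisfy linear equations.

\begin{lemma}\label{ode}
Let $V$ be a real polynomial, let $u_k$ be given by (\ref{u}), and put $\ell_k=u_{k-1}-u_{k+1}$. Then:
\begin{enumerate}
\item $\dot\ell_k=\ell_k-k(u_{k-1}+2cu_k+u_{k+1})$ for $k\ge1$;
\item $|u_k(t)|\le\max_{[-2,2]}|V|$ for all $k$ and $t$;
\item $\sum_{k\ge1}ku_k(t)^2$ is a nonincreasing function of $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{transport}), $(z-z^{-1})\dot W_t=-(z+2c+z^{-1})zW_t'$. Comparing coefficients of $z^k$ gives
\[\dot\ell_k=-(k-1)u_{k-1}-2cku_k-(k+1)u_{k+1},\]
which is (1). Part (2) holds because $J_t(\mathbb T)\subset[-2,2]$.

For (3), put $T_k^\omega=\sum_{j\ge k}ju_j\omega^j$ for $\omega=\pm1$ and $k\geq1$. Expand (\ref{transport}) at $z=0$ using (\ref{q}), and compare coefficients of $z^{-k}$. This gives
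\[\dot u_k=-\sum_{\omega=\pm1}\frac{1+\omega c}2\,\omega^k(T_k^\omega+T_{k+1}^\omega).\]
For either value of $\omega$ we have $ku_k=\omega^k(T_k^\omega-T_{k+1}^\omega)$. The sum over $k$ therefore telescopes:
\[2\sum_{k\ge1}ku_k\dot u_k=-\sum_{\omega=\pm1}(1+\omega c)(T_1^\omega)^2\le0.\qedhere\]
\end{proof}

\subsection*{Subarcs with a fixed endpoint}
If $c\equiv-1$, every subarc ends at $2$. Fix $n\ge2$ and define
\begin{equation}\chi_n\big(2(1-e^{-t})+e^{-t}(z+z^{-1})\big)=\sum_{k\in\mathbb Z}v_k(t)z^k,\qquad\tau_k=\sum_{j\ge k}(v_j+v_{j+1}).\label{v}\end{equation}
Both $v_k$ and $\tau_k$ vanish for $k\ge n$. These are the functions of Weinstein and de Branges. The next lemma is known (see, for example, the proofs of Lemmas 2.5 and 3.2 in \cite{Zhang}), and we include its short proof.

\begin{lemma}\label{weights}
We have $v_0+2\sum_{k\ge1}v_k=n$. For $1\le k\le n-1$, we have $\dot\tau_k=-kv_k$ and $\tau_k(0)=n-k$.
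\end{lemma}
\begin{proof}
The first claim is (\ref{v}) at $z=1$. When $c\equiv-1$, equation (\ref{transport}) reads $(1+z)\dot W_t=(1-z)zW_t'$. Hence $\dot v_j+\dot v_{j+1}=(j+1)v_{j+1}-jv_j$, and we sum this over $j\ge k$. Finally, the definition of $\chi_n$ gives $v_j(0)+v_{j+1}(0)=1$ for $0\le j\le n-1$.
\end{proof}

The inequality $v_k\ge0$ is the positivity statement behind \cite{dB} and \cite{Wei}. Koornwinder \cite{Koo} gave a group theoretic interpretation of that step. We need a stronger fact: among subarcs of a given length, the one ending at $2$ makes every coefficient largest in modulus.

\begin{lemma}\label{domination}
Let $u_k$ be given by (\ref{u}) with $V=\chi_n$. Then $|u_k(t)|\le v_k(t)$ for all $k$ and $t$.
\end{lemma}
\begin{proof}
Put $r=e^{-t}$. We claim that
\begin{equation}\chi_n\big((1-r)(\zeta+\zeta^{-1})+r(z+z^{-1})\big)=\sum_{j,k}A_{jk}\zeta^jz^k\quad\text{with all }A_{jk}\ge0.\label{torus}\end{equation}
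For $a\in\mathbb T$ consider the following elements of $SU(2)$:
\[D(a)=\begin{pmatrix}a&0\\0&\bar a\end{pmatrix},\qquad R=\begin{pmatrix}\sqrt{1-r}&-\sqrt r\\\sqrt r&\sqrt{1-r}\end{pmatrix}.\]
Let $\rho$ be the unitary representation of $SU(2)$ on the $(n-1)$th symmetric power of $\mathbb C^2$. It has an orthonormal basis $e_p$, $p\in\{n-1,n-3,\ldots,1-n\}$, with $\rho(D(a))e_p=a^pe_p$. Every $M\in SU(2)$ is conjugate to some $D(a)$, so $\tr\rho(M)=\chi_n(\tr M)$.

Given $\zeta,z\in\mathbb T$, choose $a,b\in\mathbb T$ with $ab=\zeta$ and $a\bar b=z$, and let $M=D(a)RD(b)R^{-1}$. Then
\[\tr M=(1-r)(\zeta+\zeta^{-1})+r(z+z^{-1}).\]
Since $\rho(R)$ is unitary,
\[\tr\rho(M)=\sum_{p,q}|\rho(R)_{pq}|^2a^pb^q=\sum_{p,q}|\rho(R)_{pq}|^2\zeta^{(p+q)/2}z^{(p-q)/2}.\]
The exponents are integers, and (\ref{torus}) follows.

By (\ref{m}) there is $\zeta\in\mathbb T$ with $m(t)=(1-r)(\zeta+\zeta^{-1})$. Then $u_k=\sum_jA_{jk}\zeta^j$, while $v_k=\sum_jA_{jk}$.
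\end{proof}

\section{Comparing a Loewner chain with the segment}
We now return to the chain of $g$, and take $c=\langle\re\kappa\rangle$. The definition of $Y_k$ gives
\begin{equation}k\beta_k=\kappa^k(Y_k-Y_{k-1}),\quad Z_k+k\beta_k=2\kappa^kY_k,\quad Z_k-k\beta_k=2\kappa^kY_{k-1}.\label{algebra}\end{equation}
Also $Y_0$ is purely imaginary, $\kappa Y_0=1-\kappa^2$, and $2\re(\kappa Y_0)=|Y_0|^2$.

\begin{lemma}\label{betadot}
For every $k\ge1$ we have $\dot\beta_k=\beta_k+\langle Z_k\rangle$ and
\begin{equation}\frac d{dt}\big(e^{-2t}k|\beta_k|^2\big)=2e^{-2t}\big\langle|Y_k|^2-|Y_{k-1}|^2\big\rangle.\label{energy}\end{equation}
\end{lemma}
\begin{proof}
Write $F_t=e^t/h_t=z^{-1}+\sum_{k\ge0}b_k(t)z^k$. By (\ref{LK}),
\[\dot F_t=F_t+zF_t'\Big\langle\frac{1+\kappa z}{1-\kappa z}\Big\rangle,\]
and so
\[\dot b_k=(k+1)b_k+2\Big\langle\kappa^k\Big(-\kappa+\sum_{j=1}^{k-1}jb_j\kappa^{-j}\Big)\Big\rangle.\]
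For $k\ge2$ the inner bracket is $Y_{k-1}$. For $k=1$ the right side is $2\beta_1+2\langle1-\kappa^2\rangle$. In both cases
\[\dot\beta_k=\beta_k+\langle k\beta_k+2\kappa^kY_{k-1}\rangle=\beta_k+\langle Z_k\rangle.\]
Now (\ref{energy}) follows because $\re(k\bar\beta_kZ_k)=|Y_k|^2-|Y_{k-1}|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Let $\Phi(t)=e^{-2t}\sum_{k\ge1}\ell_k(t)\beta_k(t)$. Since
\[(z-z^{-1})V(z+z^{-1})=\sum_{k\geq1}\lambda_k(z^k-z^{-k}),\]
we have $\ell_k(0)=\lambda_k$ and $\Phi(0)=\sum\lambda_kB_k$. The functions $\ell_k$ and $\beta_k$ are bounded, so $\Phi(t)\to0$ as $t\to\infty$.

We chose $c$ so that $2c=\langle\kappa+\bar\kappa\rangle$. Hence Lemmas \ref{ode} and \ref{betadot}, together with (\ref{algebra}), give
\begin{align*}
e^{2t}\dot\Phi&=\sum_{k\ge1}\big\langle(u_{k-1}-u_{k+1})Z_k-(u_{k-1}+(\kappa+\bar\kappa)u_k+u_{k+1})k\beta_k\big\rangle\\
&=\sum_{k\ge1}\big\langle2u_{k-1}\kappa^kY_{k-1}-2u_{k+1}\kappa^kY_k-u_k(\kappa+\bar\kappa)\kappa^k(Y_k-Y_{k-1})\big\rangle.
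\end{align*}
The coefficient of $u_0$ inside the average is $2\kappa Y_0$. For $k\ge2$, the coefficient of $u_k$ is
\[2\kappa^{k+1}Y_k-2\kappa^{k-1}Y_{k-1}-(\kappa+\bar\kappa)\kappa^k(Y_k-Y_{k-1})=(\kappa-\bar\kappa)Z_k=-Y_0Z_k.\]
For $k=1$ the second term on the left is absent, so the coefficient of $u_1$ is $2Y_0-Y_0Z_1$. Integrating $\dot\Phi$ over $[0,\infty)$ gives (\ref{complex}), and its real part is (\ref{real}).
\end{proof}

The choice $V=1$ gives
\begin{equation}B_1=-2\I[1-\kappa^2],\qquad\delta=\I[|Y_0|^2].\label{delta}\end{equation}
Summing and integrating (\ref{energy}) then yields a form of the area theorem:
\[\sum_{j=1}^kj|B_j|^2+2\I[|Y_k|^2]=2\delta.\]
In particular $\I[|Y_k|^2]\le\delta$ for all $k\geq0$, and
\begin{equation}\sum_{j\ge1}j|B_j|^2\le2\delta,\qquad\I[|Z_k|^2]\le4\delta.\label{area}\end{equation}

The next lemma is the computation of de Branges and Weinstein, carried out for the $\beta_k$ in place of the logarithmic coefficients.

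\begin{lemma}\label{quadratic}
With $v_k$ as in (\ref{v}),
\[\sum_{k=1}^{n-1}k(n-k)|B_k|^2=\I\Big[\sum_{k\ge1}v_k\big(4|Y_0|^2-|Z_k|^2\big)\Big].\]
\end{lemma}
\begin{proof}
All sums below are over $k\ge1$. Let $\Psi(t)=e^{-2t}\sum\tau_kk|\beta_k|^2$. By Lemma \ref{weights}, (\ref{algebra}) and (\ref{energy}),
\[e^{2t}\dot\Psi=\Big\langle2\sum\tau_k\big(|Y_k|^2-|Y_{k-1}|^2\big)-\sum v_k|Y_k-Y_{k-1}|^2\Big\rangle.\]
We have $\tau_k-\tau_{k+1}=v_k+v_{k+1}$ and $\tau_1+v_1=2\sum v_k$. Summation by parts therefore gives
\[\sum\tau_k\big(|Y_k|^2-|Y_{k-1}|^2\big)=\sum v_k\big(|Y_k|^2+|Y_{k-1}|^2-2|Y_0|^2\big).\]
By the parallelogram law, $e^{2t}\dot\Psi=\langle\sum v_k(|Z_k|^2-4|Y_0|^2)\rangle$. We integrate this, using $\tau_k(0)=n-k$ and $\Psi(\infty)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $V=\chi_n$ in (\ref{real}). By (\ref{delta}) and Lemma \ref{weights},
\[n\delta=\I\Big[\Big(v_0+2\sum_{k\ge1}v_k\Big)|Y_0|^2\Big].\]
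Combining these two formulae with Lemma \ref{quadratic}, we obtain
\begin{multline}
n\delta\pm\re b_n-\frac14\sum_{k=1}^{n-1}k(n-k)|B_k|^2\\
=\I\Big[(v_0\mp u_0)|Y_0|^2+\sum_{k\ge1}\Big(v_k|Y_0|^2\pm u_k\re(Y_0Z_k)+\frac{v_k}4|Z_k|^2\Big)\Big].\label{identity}
\end{multline}
By Lemma \ref{domination}, $v_0\mp u_0\ge0$, and the $k$th term of the last sum is at least $v_k(|Y_0|-|Z_k|/2)^2\ge0$. This proves (\ref{strong}), and hence (\ref{kirwan}).

If equality holds in (\ref{kirwan}), then (\ref{strong}) forces $B_1=0$. So $g(z)=z+b_0+1/z$ by the area theorem. The converse is clear.

To see that the factor $n$ is sharp, let $0<\epsilon<1$ and
\[g(1/z)=z^{-1}(1-z)^{2-2\epsilon}(1-2z\cos\theta+z^2)^\epsilon.\]
The reciprocal of this function is starlike, so $g\in\Sigma$. Put $d_0=0$ and $d_k=(1-\cos k\theta)/k$. Then $g(1/z)=(z^{-1}-2+z)\exp(2\epsilon\sum d_kz^k)$, and so
\[B_k=2\epsilon(d_{k+1}-2d_k+d_{k-1})+O(\epsilon^2).\]
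For fixed $k\geq1$ the bracket is $-k\theta^4/4+O(\theta^6)$. Hence $-b_n/\delta=B_n/B_1$ tends to $n$ if we let first $\epsilon\to0$ and then $\theta\to0$.

Finally we consider the factor $1/4$; implied constants may now depend on $n$. For small $s>0$ put $\Lambda=\log(1/s)$ and $\epsilon=s^4$. Let $\phi(t)=1/t$ on $[s^2,s]$ and $\phi(t)=0$ elsewhere, so that
\[\int\phi\,dt=\int t\phi^2\,dt=\Lambda.\]
Let $\mu_t$ be the unit mass at $\kappa=e^{i\epsilon\phi(t)}$. For $t>s$ the chain is $e^tz/(1+z)^2$, so $\beta_k$, $Y_0$ and $Z_k$ vanish. For $t\le s$ we have $|Y_0|\le2\epsilon\phi$. Lemma \ref{betadot} and Gronwall's inequality, applied backwards from $s$, give $\beta_k=O(\epsilon\Lambda)$ for $k\le n$. Since $\epsilon^2\phi^2\le\epsilon$, it follows that $Z_k=2Y_0+O(\epsilon\Lambda)$. Also $u_k-v_k=O(t)$ by (\ref{m}).

With the upper signs, the integrand in (\ref{identity}) equals
\[(v_0-u_0)|Y_0|^2+\sum_{k\ge1}\Big(v_k\big|\tfrac12Z_k-Y_0\big|^2+(u_k-v_k)\re(Y_0Z_k)\Big).\]
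This is $O(\epsilon^2(t\phi^2+\Lambda^2))$ on $[0,s]$. So the right side of (\ref{identity}) is $O(\epsilon^2(\Lambda+s\Lambda^2))$, which is $o(\epsilon^2\Lambda^2)$ as $s\to0$. On the other hand, (\ref{delta}) gives $\im B_1\sim4\epsilon\Lambda$. Hence
\[n\delta+\re b_n=\big(\tfrac14+o(1)\big)\sum_{k=1}^{n-1}k(n-k)|B_k|^2.\qedhere\]
\end{proof}

\section{Applying Theorem \ref{formula}}
In this section $n\ge2$, and implied constants are absolute unless we indicate otherwise. Given $f\in\cS$, the function
\[h_0(z)=z\big(f(-z^2)/(-z^2)\big)^{1/2}\]
is an odd member of $\cS$, and every odd member of $\cS$ arises in this way. Let $g(z)=1/h_0(1/z)$. Then $g\in\Sigma$ and $b_1=a_2/2$, so that $2-\re a_2=2\delta$. Moreover
\begin{equation}\Big(\frac z{f(z)}\Big)^{1/2}=1-z+\sum_{j\ge1}(-1)^jB_{2j-1}z^j=(1-z)\Big(1+\sum_{k\ge1}E_kz^k\Big),\label{E}\end{equation}
where $E_k=\sum_{j=1}^k(-1)^jB_{2j-1}$. Put
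\[H_n=\sum_{j=1}^n\frac1{2j-1}=\frac12\log n+O(1),\qquad\eta=\sqrt{2\delta H_n}.\]

\begin{lemma}\label{Ek}
For $1\le k\le n$,
\[|E_k|\le\eta,\qquad|E_n-E_k|\le\sqrt{\delta\log(n/k)},\qquad\re E_k=O\big(n\delta\sqrt{\log n}\big).\]
\end{lemma}
\begin{proof}
The first two bounds follow from (\ref{area}), the Cauchy--Schwarz inequality and $H_n-H_k\le\frac12\log(n/k)$.

For the third, take $V=\sum_{j=1}^k(-1)^j\chi_{2j-1}$ in Theorem \ref{formula}. Then
\[u_{2i}(0)=\sum_{j=|i|+1}^k(-1)^j\in\{0,1,-1\}\quad\text{for }|i|<k,\]
and all other $u_j(0)$ vanish. So $|V|\le2k$ on $[-2,2]$ and $\sum_{j\geq1} ju_j(0)^2\le k^2$. By Lemma \ref{ode}, $|u_0|\le2k$ and $\sum_{j\geq1} ju_j^2\le k^2$ for all $t$. Now (\ref{real}), (\ref{delta}), (\ref{area}) and the Cauchy--Schwarz inequality give
\[|\re E_k|\le2k\delta+k\sqrt\delta\Big(\sum_{j=1}^{2k}\frac{\I[|Z_j|^2]}j\Big)^{1/2}\le2k\delta\big(1+\sqrt{1+\log2k}\big).\qedhere\]
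\end{proof}

The next proposition says that, for small $\delta$, the real part of $a_n$ is close to that for a rotation of the Koebe function.

\begin{proposition}\label{rotation}
Suppose that $n\eta\le2$, and let $y=\im E_n$. Then
\[n-\re a_n=n\big(1-\cos((n-1)y)\big)+O\big(n^3\delta\sqrt{\log n}\big).\]
\end{proposition}
\begin{proof}
Raising (\ref{E}) to the power $-2$ gives
\[a_n=n+\sum_{p\ge1}(-1)^p(p+1)M_p,\qquad M_p=\sum_{k_1,\ldots,k_p\ge1}(n-k_1-\cdots-k_p)_+\,E_{k_1}\cdots E_{k_p},\]
where $x_+=\max(x,0)$. The weights in $M_p$ add up to $\binom n{p+1}$. Those in which a given index equals $k<n$ add up to $\binom{n-k}p\le n^p/p!$.

By Lemma \ref{Ek}, $\re M_1=O(n^3\delta\sqrt{\log n})$. The same lemma and the hypothesis $n\eta\le2$ give $\re E_n=O(\sqrt\delta)$. Since $\sum_{k\le n}\sqrt{\log(n/k)}\le n$, we obtain
\[\sum_{k=1}^n|E_k-iy|=O(n\sqrt\delta).\]
Replace the factors $E_{k_j}$ in $M_p$ by $iy$, one at a time. All these numbers have modulus at most $\eta$, so
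\[M_p-\binom n{p+1}(iy)^p=O\Big(p\eta^{p-1}\frac{n^p}{p!}\,n\sqrt\delta\Big)=O\Big(n^2\sqrt\delta\,\frac{(n\eta)^{p-1}}{(p-1)!}\Big).\]
After multiplication by $p+1$, the sum of these errors over $p\ge2$ is $O(n^3\eta\sqrt\delta)$, which is $O(n^3\delta\sqrt{\log n})$. Using $(p+1)\binom n{p+1}=n\binom{n-1}p$ and $\re(iy)=0$, we conclude that
\[\re a_n=n\re(1-iy)^{n-1}+O\big(n^3\delta\sqrt{\log n}\big).\]
Finally $|y|\le\eta\le2/n$, so $(1-iy)^{n-1}=e^{-i(n-1)y}+O(n\eta^2)$, and $n^2\eta^2=O(n^3\delta)$.
\end{proof}

\subsection*{An example}
We show that the bound $|y|\le\eta$ is asymptotically attained. Fix $n$, and take $V=\sum_{j=1}^n(-1)^j\chi_{2j-1}$ and $c\equiv0$. Then $m\equiv0$, and $u_1\equiv0$ because $V$ is even. To find $u_0$, we use $\sum_{k\geq1}\chi_k(x)s^{k-1}=(1-xs+s^2)^{-1}$ and
\[\frac1{2\pi}\int_0^{2\pi}\frac{d\theta}{1-2rs\cos\theta+s^2}=\big(1-2(2r^2-1)s^2+s^4\big)^{-1/2}=\sum_{j\ge0}P_j(2r^2-1)s^{2j},\]
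where $P_j$ is the Legendre polynomial. By the parity and orthogonality of the $P_j$,
\[u_0(t)=-\sum_{j=0}^{n-1}P_j(1-2e^{-2t}),\qquad\int_0^\infty e^{-2t}u_0(t)^2\,dt=\frac{H_n}2.\]

Now let $\mu_t$ have mass $1/2$ at each of the points $\pm\exp(i\epsilon u_0(t)/2)$. Then indeed $\langle\re\kappa\rangle=0$. The integral in (\ref{LK}) is even in $z$, so by uniqueness the chain is odd. Its initial element therefore comes from some $f_\epsilon\in\cS$. By (\ref{delta}),
\[\delta=\I\big[|1-e^{i\epsilon u_0}|^2\big]=\tfrac12\epsilon^2H_n+O_n(\epsilon^4).\]
By (\ref{area}), the terms of (\ref{complex}) that contain $Z_k$ contribute $O_n(\delta)$. Hence
\[E_n=-2\I\big[(1-e^{i\epsilon u_0})u_0\big]+O_n(\delta)=i\epsilon H_n+O_n(\epsilon^2).\]
Thus $\delta>0$ for small $\epsilon>0$, and
\begin{equation}\delta\to0,\qquad y^2/\delta\to2H_n\qquad\text{as }\epsilon\to0.\label{example}\end{equation}
By (\ref{area}) and (\ref{E}), $f_\epsilon$ tends to the Koebe function.

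\begin{proof}[Proof of Theorem \ref{bombieri}]
Let $f\in\cS$. If $n\eta\le2$, then Proposition \ref{rotation} and $|y|\le\eta$ give
\[n-\re a_n\le n^3\delta H_n+O\big(n^3\delta\sqrt{\log n}\big).\]
If $n\eta>2$, then de Branges' inequality $|a_n|\le n$ \cite{dB} gives
\[n-\re a_n\le2n\le\tfrac12n^3\eta^2=n^3\delta H_n.\]
Since $2-\re a_2=2\delta$, we get $c_n\le\frac12n^3H_n+O(n^3\sqrt{\log n})$.

For the lower bound, apply Proposition \ref{rotation} to $f_\epsilon$, divide by $2\delta$, and let $\epsilon\to0$ with $n$ fixed. By (\ref{example}),
\[c_n^*\ge\tfrac12n(n-1)^2H_n-O\big(n^3\sqrt{\log n}\big).\]
The theorem follows because $c_n^*\le c_n$ and $H_n=\frac12\log n+O(1)$.
\end{proof}

\section{Generalizing Theorem \ref{main}}
\subsection{Other directions}
The segment need not be horizontal. Inequalities of the following kind with $n=3$ are used in the proof of the Zalcman conjecture in \cite[Lemma 2.7]{Zhang}.

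\begin{corollary}
Suppose that $g\in\Sigma$, $n\ge2$ and $|\omega|\le1$. Then
\[|\re(b_n\omega^{n+1})|\le n\big(1-\re(b_1\omega^2)\big).\]
\end{corollary}
\begin{proof}
For $|\omega|=1$, apply Theorem \ref{main} to $\omega g(z/\omega)$. The general case follows from the minimum principle for the harmonic functions $\re(n-nb_1\omega^2\pm b_n\omega^{n+1})$.
\end{proof}

For even $n$, the rotation with $\omega=-1$ shows that the constant $n$ is also sharp in $\re b_n\le n(1-\re b_1)$. For odd $n$ we do not determine the best constant for this sign, which is opposite to the one in Kirwan's conjecture.

\subsection{Values of the function}
Theorem \ref{main} also controls the part of $g$ that is symmetric in the real axis.

\begin{corollary}
Suppose that $g\in\Sigma$ and $b_0=0$. Then for $|z|>1$,
\[\left|\frac{g(z)+\overline{g(\bar z)}}2-z-\frac1z\right|\le\frac{|z|}{(|z|-1)^2}\Big(1-\re b_1-\frac14\sum_{k\ge1}\frac{k|B_k|^2}{|z|^k}\Big).\]
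\end{corollary}
\begin{proof}
The left side is at most $\sum_{n\ge1}|\re B_n||z|^{-n}$. Use $|\re B_1|=\delta$ and (\ref{strong}), and sum over $n$.
\end{proof}

\end{document}
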